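\documentclass[a4paper, 10pt]{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{examples}[theorem]{Examples}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\maxdeg}{maxdeg}
\DeclareMathOperator{\Syz}{Syz}
\DeclareMathOperator{\Ack}{Ack}

\numberwithin{equation}{section}

\begin{document}
\title{The regularity of prime ideals of given degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Castelnuovo--Mumford regularity, prime ideals, projective dimension, Stillman's question, Ackermann function}

\subjclass[2020]{13D02, 13D05, 13F20}

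\begin{abstract}
Let $P$ be a homogeneous prime ideal of degree $e$ in a polynomial ring over an algebraically closed field. Its Castelnuovo--Mumford regularity is bounded by a function of $e$ alone, but not by a polynomial. We show that it is not bounded by any primitive recursive function of $e$. More precisely, in Knuth's notation the optimal bound is $2 \uparrow^{\Theta(e)} 3$, and the same holds for the degrees of the generators of $P$ and for its projective dimension. The examples come from a lower bound in Stillman's problem: over every field, there are $2n$ forms of degree $d$ which define a ring of projective dimension at least $2 \uparrow^{d-2} n$. For every $d$, this is best possible up to one arrow. In particular, the projective dimension can be exponential in the number of cubics, and a tower whose height is linear in the number of quartics.
\end{abstract}

\maketitle

\section{Introduction} \label{1}

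Let $k$ be an algebraically closed field and let $P$ be a nondegenerate homogeneous prime ideal of degree $e$ in a polynomial ring over $k$. This paper deals with the question of how complicated the equations and syzygies of $P$ can be when $e$ is given and the number of variables is not restricted. Eisenbud and Goto \cite{Ei-Go84} conjectured that $\reg (P) \le e - \operatorname{ht} (P) + 1$, and this holds for curves (\cite{G-L-P83}). McCullough and Peeva \cite{Mc-Pe18} disproved the conjecture and showed that no polynomial in $e$ bounds the regularity. On the other hand, Caviglia, Chardin, McCullough, Peeva and Varbaro \cite{C-C-M-P-V19} proved that some function of $e$ does. The size of this function has remained open. The recent paper \cite{Ca-Hi26} records exponential growth as the lower bound, and
\[
\reg (P) \le (e^2) \uparrow^{e^4-1} (e+2) \,,
\]
due to Caviglia, Liang and Meng \cite{C-L-M25}, as the best upper bound (Knuth's arrows are recalled in Section \ref{2}).

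The existence of a bound rests on the answer to Stillman's question. Ananyan and Hochster \cite{An-Ho20a} proved that there is a finite bound for the projective dimension of $S/I$, where $S$ is any polynomial ring over $k$ and $I$ is generated by $n$ forms of degree at most $d$. We denote the least such bound by $\pd (n,d)$. Here the gap is equally wide. The explicit upper bounds are huge (see \cite{An-Ho20b, C-L-M25}), whereas the examples of McCullough \cite{Mc11} grow polynomially in $n$ for fixed $d$, and those of Beder et al.\ \cite{B-M-N-S-S-S11} give $\pd (3, p^2) \ge p^{p-1}$.

We show that in both problems the truth is of Ackermann type. Our main tool is the notion of an ideal which \emph{exposes} a set of variables (see Definition \ref{3.1}). An ideal exposing $N$ variables can be combined with any $2N$ forms at the price of only two new generators, whose degree is larger by one. If these $2N$ forms expose variables themselves, then the step can be repeated, and the resulting double recursion is the one which defines the arrows. This gives a lower bound on $\pd (n,d)$ with $d-2$ arrows (Theorem \ref{4.1}). The method of Ananyan and Hochster, together with an argument of Kazhdan, Lampert and Polishchuk \cite{K-L-P24}, gives an upper bound with $d-1$ arrows (see Corollary \ref{4.4} and Remark \ref{4.5}).

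In Section \ref{5} we turn to prime ideals. We lower the number of arrows in the upper bound from $e^4-1$ to $e+1$, and we construct prime ideals of height three for which $\lfloor e/32 \rfloor - 12$ arrows are needed. Thus the number of arrows is determined up to a constant factor, and none of the regularity, the degrees of the generators and the projective dimension has a primitive recursive bound in terms of the degree (Theorem \ref{5.3}).

\section{Preliminaries} \label{2}

For general background we refer to \cite{Ei95}. Let $\N = \{1, 2, \ldots \}$ and, for $a, b \in \Z$, let $[a,b]$ be the set of integers from $a$ to $b$. Throughout, $k$ is a field. Polynomial rings over $k$ have finitely many variables, all of degree one, and a \emph{form} is a homogeneous polynomial. Let $S$ be such a ring, $\mathfrak m$ the ideal generated by its variables, and $I \subset \mathfrak m$ a nonzero homogeneous ideal. For a finitely generated graded $S$-module $M$, we denote by $\pd (M)$ its projective dimension, by $\reg (M)$ its regularity, and by $\maxdeg (M)$ the largest degree of a minimal generator. Thus $\maxdeg (I) \le \reg (I) = \reg (S/I) + 1$.

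The ring $S/I$ has depth zero if and only if there is a form $w \notin I$ with $\mathfrak m^j w \subset I$ for some $j \in \N$. In that case $\pd (S/I) = \dim S$ by the Auslander--Buchsbaum formula, and $\reg (S/I) \ge \deg w$.

For a tuple $\boldsymbol f = (f_1, \ldots, f_r)$ of forms in $S$, we set
\[
\Syz (\boldsymbol f) = \{ (c_1, \ldots, c_r) \in S^r \mid c_1f_1 + \ldots + c_rf_r = 0 \} \,,
\]
and we denote by $\mathsf s (\boldsymbol f)$ the smallest $D \ge 0$ such that this module is generated by vectors all of whose entries have degree at most $D$.

\medskip
\noindent
{\bf Arrows.} For $d \ge 2$, we define $A_d \colon \N \to \N$ by
\[
A_2 (n) = 2n \,, \qquad A_{d+1} (1) = 2 \,, \qquad A_{d+1} (n+1) = A_d \big( A_{d+1} (n) \big) \,.
\]
In Knuth's notation, $A_d (n) = 2 \uparrow^{d-2} n$. Thus $A_3 (n) = 2^n$, and $A_4 (n)$ is a tower of $n$ twos. By induction, every $A_d$ is strictly increasing and satisfies $A_d (n) \ge 2n$. Hence $A_{d+1} (n) \ge A_d (2n-2)$ for $n \ge 2$, and so
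\begin{equation} \label{shift}
A_{d+j} (n) \ge A_d (n+j) \quad \text{for all} \ n \ge 3 \ \text{and} \ j \ge 0 \,.
\end{equation}
The $j$-th iterate $A_d^{\,j}$ of $A_d$ satisfies
\begin{equation} \label{iterate}
A_d^{\,j} \big( A_{d+1} (n) \big) = A_{d+1} (n+j) \,.
\end{equation}
We set
\[
\mathsf A (d) = A_d (3) = 2 \uparrow^{d-2} 3 \,.
\]
For $m \ge 2$, the Ackermann--P\'eter function is $\Ack (m,n) = A_m (n+3) - 3$, and \eqref{shift} gives $\mathsf A (2m) > \Ack (m,m)$. It is classical that $\Ack (m,m)$ eventually exceeds every primitive recursive function of $m$ (see \cite{Ro84}). Consequently, for fixed $a, b \in \N$, the same is true of the function $m \mapsto \mathsf A (\lfloor m/a \rfloor - b)$.

\medskip
\noindent
{\bf Regular sequences.} Let $g_1, \ldots, g_s \in \mathfrak m$ be a regular sequence of forms and $R = k[g_1, \ldots, g_s]$. Then the $g_i$ are algebraically independent and $S$ is a free $R$-module. The polynomial ring $T = k[z_1, \ldots, z_s]$ is also a graded free $R$-module, via $g_i \mapsto z_i^{\deg g_i}$. Hence, for every homogeneous ideal $\mathfrak a \subset R$, the ideals $\mathfrak a S$ and $\mathfrak a T$ have the same graded Betti numbers. By a theorem of Caviglia and Sbarra \cite{Ca-Sb05}, an ideal generated by forms of degree at most $D$ in $s \ge 2$ variables has regularity at most $(2D)^{2^{s-2}}$. Therefore, if $I$ is generated by forms in $R$ of degree at most $D$, then
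\begin{equation} \label{small}
\pd (S/I) \le s \quad \text{and} \quad \reg (I) \le (2D)^{2^s} \,.
\end{equation}
Moreover, for a form $q \in R$, flatness implies that $I : q$ is again generated by forms in $R$.

\medskip
\noindent
{\bf Prime ideals.} Let $P \subset S$ be a nonzero homogeneous prime ideal. Its \emph{degree} is the multiplicity of $S/P$, and $P$ is called \emph{nondegenerate} if it contains no nonzero linear form. We need the following two results.

\begin{lemma}[McCullough--Peeva, {\cite[Theorem 1.6]{Mc-Pe18}}] \label{2.1}
Let $I \subset S$ be minimally generated by the forms $\boldsymbol f = (f_1, \ldots, f_r)$, where $r \ge 2$. Then there are a polynomial ring $T$ over $k$ and a nondegenerate homogeneous prime ideal $P \subset T$, of height $r$ and of degree $2 \prod_{i=1}^r (\deg f_i + 1)$, such that
\[
\maxdeg (P) \ge \maxdeg \big( \Syz (\boldsymbol f) \big) \ge \mathsf s (\boldsymbol f) \quad \text{and} \quad \pd (T/P) \ge \pd (S/I) \,.
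\]
\end{lemma}

\begin{lemma} \label{2.2}
Let $k$ be algebraically closed and let $P$ be nondegenerate, of height $h$ and of degree at most $e$. Then $h \le e-1$, and the ideal $Q$ generated by the forms of degree $e$ in $P$ satisfies $\sqrt Q = P$ and $QS_P = PS_P$.
\end{lemma}

\begin{proof}
The inequality is the classical lower bound for the degree of a nondegenerate variety. The remaining assertion is Mumford's argument with cones (\cite[proof of Theorem 1]{Mu70}), which we recall. It is trivial for $h=1$. Let $h \ge 2$ and let $V$ be the projective variety of $P$. For every linear space $\Lambda$ of dimension $h-2$ which is disjoint from $V$, the cone over $V$ with vertex $\Lambda$ is a hypersurface of degree at most $e$. A given point outside $V$ does not lie on the cone for general $\Lambda$. At a given smooth point of $V$, the cone is smooth for general $\Lambda$, and its tangent hyperplane is a general hyperplane through the tangent space of $V$. Thus the equations of the cones cut out $V$ as a set, and as a scheme near every smooth point. The same then holds for their multiples of degree $e$.
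\end{proof}

\section{Exposed variables} \label{3}

In this section $k$ is an arbitrary field, and $X$ and $X'$ are disjoint finite nonempty sets of variables.

\begin{definition} \label{3.1}
Let $I \subset k[X]$ be a homogeneous ideal and $Y \subset X$. We say that $I$ \emph{exposes} $Y$ if there are integers $a_x \ge 2$, for $x \in X$, such that
\[
K = (x^{a_x} \mid x \in X) \quad \text{and} \quad v = \prod_{x \in X \setminus Y} x^{a_x - 1}
\]
satisfy $I \subset K$ and $I : v = K : v$. In that case we call $w = \prod_{x \in X} x^{a_x-1}$ the associated \emph{socle monomial}.
\end{definition}

Since $K : v$ is generated by the variables in $X \setminus Y$ and the powers $y^{a_y}$ with $y \in Y$, an ideal $I \subset K$ satisfies $I : v = K : v$ if and only if
\begin{equation} \label{criterion}
xv \in I \ \text{ for all } \ x \in X \setminus Y \qquad \text{and} \qquad y^{a_y} v \in I \ \text{ for all } \ y \in Y \,.
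\end{equation}

\begin{lemma} \label{3.2}
Suppose that $I \subset S = k[X]$ exposes $Y$, with socle monomial $w$.
\begin{enumerate}
\item We have $w \notin K$ and $xw \in I$ for all $x \in X$. In particular, $\pd (S/I) = |X|$ and $\reg (S/I) \ge |X|$.

\item Let $S' = k[X \cup X']$, let $h_y \in S'$ for $y \in Y$, and let $g = \sum_{y \in Y} y h_y$. Then $w h_y \in IS' + gS'$ for all $y \in Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. No generator of the monomial ideal $K$ divides $w$, and so $w \notin K \supset I$. The monomial $xw$ is a multiple of $xv$ if $x \notin Y$, and a multiple of $x^{a_x} v$ if $x \in Y$. Thus it lies in $I$ by \eqref{criterion}. Hence $S/I$ has depth zero, and $\reg (S/I) \ge \deg w \ge |X|$.

2. Let $y \in Y$. For $z \in Y \setminus \{y\}$, the monomial $(w/y) z$ is a multiple of $z^{a_z} v$, and so it lies in $I$. Therefore $(w/y) g \equiv w h_y$ modulo $IS'$.
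\end{proof}

The idea of storing several polynomials as the coefficients of a single one, from which they are recovered modulo pure powers, goes back to Burch \cite{Bu68} and Kohn \cite{Ko72}, and it is the basis of the examples in \cite{Mc11, B-M-N-S-S-S11}. The point of Lemma \ref{3.2}.2 is that the pure powers need not be among the generators of $I$. They may have been recovered at an earlier stage, and this permits the following composition.

\begin{proposition} \label{3.3}
Suppose that $I \subset k[X]$ exposes $Y$ and that $I' \subset k[X']$ exposes $Y'$. Suppose further that $I'$ is generated by $2|Y|$ forms $f_{y,j}$ of degree $d-1$, where $y \in Y$ and $j \in [1,2]$. Then
\[
g_1 = \sum_{y \in Y} y f_{y,1} \quad \text{and} \quad g_2 = \sum_{y \in Y} y f_{y,2}
\]
are forms of degree $d$, and the ideal $J = (I, g_1, g_2) \subset k[X \cup X']$ exposes $Y'$.
\end{proposition}

\begin{proof}
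Let $K$ and $w$ belong to $I$, and let $K'$ and $v'$ belong to $I'$, as in Definition \ref{3.1}. We keep all exponents $a_x$. Since $I \subset K$ and $f_{y,j} \in K'$, we have $J \subset (K, K')$. The product of the $x^{a_x-1}$ over all $x \in (X \cup X') \setminus Y'$ equals $wv'$, and it remains to check \eqref{criterion} for this monomial.

If $x \in X$, then $xwv' \in J$ by Lemma \ref{3.2}.1. By Lemma \ref{3.2}.2, we have $w f_{y,j} \in J$ for all $y$ and $j$, that is, $wI' \subset J$. Now $xv' \in I'$ for $x \in X' \setminus Y'$, and $y^{a_y} v' \in I'$ for $y \in Y'$. Multiplying these elements by $w$, we obtain the remaining conditions.
\end{proof}

\begin{examples} \label{3.4}~

\smallskip
{\bf 1. Pure powers.} For $d \ge 2$, the ideal $(x^d \mid x \in X)$ exposes $X$. Indeed, it coincides with $K$ when all exponents are equal to $d$.

\smallskip
{\bf 2. Cubics.} Let $n \in \N$ and consider variables $x_{i,j}$, where $i \in [1,n]$ and $j \in [1, 2^i]$. Let $I$ be generated by the $2n$ cubics
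\[
x_{1,1}^3 \,, \quad x_{1,2}^3 \,, \quad \sum_{j=1}^{2^i} x_{i,j} \, x_{i+1,2j-1}^2 \quad \text{and} \quad \sum_{j=1}^{2^i} x_{i,j} \, x_{i+1,2j}^2 \,, \quad \text{where} \ i \in [1,n-1] \,.
\]
Applying Proposition \ref{3.3} $n-1$ times, each time to an ideal $I'$ of squares, we see that $I$ exposes the $2^n$ variables $x_{n,j}$. By Lemma \ref{3.2}.1, its quotient ring has projective dimension $2^{n+1}-2$.
\end{examples}

\section{The growth of Stillman's bound} \label{4}

We begin with the lower bound, which is valid over every field.

\begin{theorem} \label{4.1}
Let $d \ge 2$ and $n \in \N$. There are a polynomial ring $S$ over $k$ and an ideal $I \subset S$, generated by $2n$ forms of degree $d$, which exposes a set of $A_d (n)$ variables. In particular,
\[
\pd (S/I) \ge 2 \uparrow^{d-2} n \quad \text{and} \quad \reg (S/I) \ge 2 \uparrow^{d-2} n \,.
\]
\end{theorem}

\begin{proof}
We use induction on $d$ and, for fixed $d$, induction on $n$. If $d=2$ or $n=1$, then $A_d (n) = 2n$, and we take the $d$-th powers of $2n$ variables (Example \ref{3.4}.1).

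Let $d \ge 3$ and let $I$ be generated by $2n$ forms of degree $d$ and expose $N = A_d (n)$ variables. By the induction hypothesis for $d-1$, there is an ideal $I'$, in new variables, which is generated by $2N$ forms of degree $d-1$ and exposes $A_{d-1} (N) = A_d (n+1)$ variables. Proposition \ref{3.3} yields an ideal which is generated by $2n+2$ forms of degree $d$ and exposes these variables. This completes the induction, and the inequalities follow from Lemma \ref{3.2}.1.
\end{proof}

To see how far Theorem \ref{4.1} is from the truth, we follow Ananyan and Hochster \cite{An-Ho20a} and replace forms by forms of smaller degree until a regular sequence is reached. The single step is supplied by the next lemma, whose proof is the power series argument of Kazhdan, Lampert and Polishchuk \cite{K-L-P24}.

\begin{lemma} \label{4.2}
Let $k$ be algebraically closed and let $g_1, \ldots, g_s \in S$ be nonzero forms of positive degree which are not a regular sequence. Then there is some $\delta \in \N$ such that a nontrivial linear combination of those $g_i$ which have degree $\delta$ is a sum of at most $(\delta - 1)(s-1)$ products of two forms with degrees in $[1, \delta-1]$.
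\end{lemma}

\begin{proof}
The affine zero set of $g_1, \ldots, g_s$ has an irreducible component $Z$ of codimension $c \le s-1$. Let $a$ be a smooth point of the reduced variety $Z$. The differentials of the $g_i$ at $a$ lie in the conormal space of $Z$, which has dimension $c$. Hence there are $\lambda_1, \ldots, \lambda_s \in k$, not all zero, such that the differential of $F = \sum_i \lambda_i g_i$ vanishes at $a$.

In the coordinates centered at $a$, the ideal of $Z$ in the power series ring is generated by $c$ series $h_1, \ldots, h_c$ without constant terms and with linearly independent linear terms. Thus $F(a+x) = \sum_{j=1}^c h_j q_j$ with power series $q_j$. Since the left side has no linear term, no $q_j$ has a constant term. Let $\delta$ be the largest degree of a form $g_i$ with $\lambda_i \ne 0$. We denote homogeneous components by a second index, and comparing the components of degree $\delta$, we obtain
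\[
\sum_{\deg g_i = \delta} \lambda_i g_i = \sum_{j=1}^c \sum_{l=1}^{\delta-1} h_{j,l} \, q_{j, \delta - l} \,. \qedhere
\]
\end{proof}

\begin{theorem} \label{4.3}
Let $k$ be algebraically closed, $d \ge 2$ and $n \ge 7$. Any family of at most $n$ forms in $S$ of degree at most $d$ lies in a subalgebra which is generated by a regular sequence of at most $A_{d+1} (3n)$ forms.
\end{theorem}

\begin{proof}
We start with the list of the given forms, omitting constants. Suppose that the current list $g_1, \ldots, g_s$ is not a regular sequence. We choose a relation as in Lemma \ref{4.2}, delete one form of degree $\delta$ which occurs in the linear combination with a nonzero coefficient, and append the nonzero factors of the products. We call this a \emph{step of degree} $\delta$. The algebra generated by the new list contains the old list, and the new length is at most $(2 \delta - 1)s$. The numbers of forms of degrees $d, d-1, \ldots, 1$ decrease lexicographically. So the process ends, and it ends with a regular sequence. It suffices to prove the following assertion.

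\begin{enumerate}
\item[{\bf A.}\,] Let $\delta \ge 2$ and $L \ge 7$. Any sequence of steps of degrees at most $\delta$ takes a list of length at most $L$ to a list of length at most $A_{\delta+1} (3L)$.
\end{enumerate}

{\it Proof of \,{\bf A}}.\, None of these steps creates a form of degree $\delta$, and therefore at most $L$ of them have degree $\delta$. If $\delta = 2$, then the final length is at most $3^L L \le 2^{3L} = A_3 (3L)$, because steps of degree one do not increase the length.

Let $\delta \ge 3$ and suppose that {\bf A} holds for $\delta - 1$. For every $m \ge 7$, inequality \eqref{shift} gives
\[
A_{\delta} (m) \ge 2^{m + \delta - 3} \ge 15 \cdot 2^{\delta-3} m \ge 3 (2 \delta - 1) m \,.
\]
We cut the sequence immediately before each step of degree $\delta$. This gives at most $L+1$ pieces, each consisting of at most one step of degree $\delta$ followed by steps of smaller degree. Each piece takes a list of length at most $m$, where $m \ge 7$, to a list of length at most $A_{\delta} \big( 3 (2 \delta - 1) m \big) \le A_{\delta}^{\,2} (m)$. Since $L \le A_{\delta+1} (L-2)$, it follows from \eqref{iterate} that the final length is at most
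\[
A_{\delta}^{\,2L+2} (L) \le A_{\delta}^{\,2L+2} \big( A_{\delta+1} (L-2) \big) = A_{\delta+1} (3L) \,. \qedhere
\]
\end{proof}

\begin{corollary} \label{4.4}
Let $k$ be any field, $d \ge 2$ and $n \ge 7$. Then
\[
2 \uparrow^{d-2} \lfloor n/2 \rfloor \ \le \ \pd (n,d) \ \le \ 2 \uparrow^{d-1} (3n) \,.
\]
\end{corollary}

\begin{proof}
The lower bound is Theorem \ref{4.1}. Projective dimension does not change under field extensions, and so the upper bound follows from Theorem \ref{4.3} and \eqref{small}.
\end{proof}

\begin{remark} \label{4.5}~

\smallskip
1. For no fixed $d \ge 3$ is $\pd (n,d)$ bounded by a polynomial in $n$, and for no fixed $d \ge 4$ is it bounded by a tower of exponentials of fixed height.

\smallskip
2. For each fixed $d$, Corollary \ref{4.4} gives a bound which is primitive recursive in $n$. There is no such bound in $d$ for fixed $n \ge 6$, because $\pd (6,d) \ge \mathsf A (d)$ by Theorem \ref{4.1}. Proposition \ref{5.2} will show that three forms already suffice for this, whereas $\pd (2,d) = 2$.

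\smallskip
3. We do not know whether $d-2$ or $d-1$ arrows are needed. In particular, our construction gives nothing new for quadrics.
\end{remark}

\section{Bounds for prime ideals} \label{5}

In this section $k$ is algebraically closed. For $e \ge 2$, we let $P \subset S$ run through all nonzero nondegenerate homogeneous prime ideals of degree at most $e$ in all polynomial rings over $k$, and we set
\[
\mathsf m (e) = \sup \maxdeg (P) \,, \quad \mathsf r (e) = \sup \reg (P) \quad \text{and} \quad \mathsf p (e) = \sup \pd (S/P) \,.
\]
Clearly, $\mathsf m (e) \le \mathsf r (e)$. For the upper bound we apply Theorem \ref{4.3} to a complete intersection inside $P$, as was done with the theorem of Ananyan and Hochster in \cite{C-C-M-P-V19}, and we recover $P$ by linkage (compare \cite{Ca-Hi26}).

\begin{proposition} \label{5.1}
For all $e \ge 7$, we have $\mathsf r (e) \le \mathsf A (e+3)$ and $\mathsf p (e) \le \mathsf A (e+3)$.
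\end{proposition}

\begin{proof}
Let $P \subset S$ be as above and of height $h$, and let $f_1, \ldots, f_{h+1}$ be general forms of degree $e$ in $P$. By Lemma \ref{2.2}, we have $h+1 \le e$, the ideal $C = (f_1, \ldots, f_h)$ is a complete intersection with $CS_P = PS_P$, and $f_{h+1}$ lies in no associated prime of $C$ other than $P$. Thus $C = P \cap C'$, where $C'$ is the intersection of the remaining primary components (and $C' = S$ if there are none). It follows that
\[
C : f_{h+1} = C' \not\subset P \qquad \text{and} \qquad C : q = P \quad \text{for every} \ q \in C' \setminus P \,.
\]

By Theorem \ref{4.3}, the forms $f_1, \ldots, f_{h+1}$ lie in an algebra $R$ which is generated by a regular sequence of at most $M = A_{e+1} (3e)$ forms. We set $\beta (D) = (2D)^{2^M}$. Let $D \ge e$ and let $q \in R \setminus C$ be a form of degree at most $D$. Then $C : q$ is generated by forms in $R$, and
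\begin{equation} \label{colon}
\reg (C : q) \le \beta (D) \,.
\end{equation}
Indeed, this is \eqref{small} if $q$ is a constant. Otherwise, the exact sequence
\[
0 \to \big( S/(C:q) \big) (- \deg q) \to S/C \to S/(C,q) \to 0
\]
gives $\reg (C:q) + \deg q \le \max \{ \reg (C), \reg (C,q) + 1 \}$, and we apply \eqref{small} to $C$ and to $(C,q)$.

By \eqref{colon}, applied to $f_{h+1}$ if $C' \ne S$, the ideal $C'$ is generated by forms in $R$ of degree at most $\beta (e)$. One of them, say $q$, does not lie in $P$. Hence $P = C : q$ is generated by forms in $R$, so that $\pd (S/P) \le M$, and
\[
\reg (P) \le \beta \big( \beta (e) \big) \le (4e)^{4^M} \le 2^{2^{3M}} \le A_3^{\,3} (M) \le A_e^{\,3} (M) = A_{e+1} (3e+3) \,.
\]
Finally, $A_{e+2} (3) \ge 2^{e+2} \ge 3e+3$ by \eqref{shift}, and therefore
\[
M \le A_{e+1} (3e+3) \le A_{e+1} \big( A_{e+2} (3) \big) = A_{e+2} (4) \le \mathsf A (e+3) \,. \qedhere
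\]
\end{proof}

By Lemma \ref{2.1}, the degrees of the generators of an ideal enter multiplicatively into the degree of the associated prime. In order to match Proposition \ref{5.1}, we therefore need examples in which only one generator has large degree. They are provided by the following result, which holds over every field and is proved at the end of the section.

\begin{proposition} \label{5.2}
For every $d \ge 3$, there is a triple $\boldsymbol f$ of forms of degrees $3$, $3$ and $d+9$ which minimally generates an ideal $I$ of a polynomial ring $S$ and satisfies
\[
\pd (S/I) \ge \mathsf A (d) \quad \text{and} \quad \mathsf s (\boldsymbol f) \ge \mathsf A (d) \,.
\]
\end{proposition}

\begin{theorem} \label{5.3}
For all $e \ge 416$, each of $\mathsf m (e)$, $\mathsf r (e)$ and $\mathsf p (e)$ lies between
\[
2 \uparrow^{\lfloor e/32 \rfloor - 12} 3 \qquad \text{and} \qquad 2 \uparrow^{e+1} 3 \,,
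\]
and the lower bound holds already for prime ideals of height three. In particular, each of the three functions eventually exceeds every primitive recursive function.
\end{theorem}

\begin{proof}
The upper bound is Proposition \ref{5.1}. We set $d = \lfloor e/32 \rfloor - 10 \ge 3$ and apply Lemma \ref{2.1} to the triple from Proposition \ref{5.2}. This gives a nondegenerate homogeneous prime ideal $P \subset T$ of height three and of degree
\[
2 \cdot 4 \cdot 4 \cdot (d+10) \le e
\]
with $\reg (P) \ge \maxdeg (P) \ge \mathsf A (d)$ and $\pd (T/P) \ge \mathsf A (d)$. Since $\mathsf A (d) = 2 \uparrow^{d-2} 3$, the lower bound follows. The last assertion follows from the properties of $\mathsf A$ recalled in Section \ref{2}.
\end{proof}

It remains to prove Proposition \ref{5.2}. We first add two forms to the ideal of Theorem \ref{4.1} in order to force a first syzygy of large degree. Then we reduce the number of generators by the device of Burch and Kohn.

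\begin{lemma} \label{5.4}
For every $d \ge 3$, there is a tuple $\boldsymbol f$ of eight forms of degree $d$, in a polynomial ring $S$ with at least $\mathsf A (d)$ variables, such that $S/(\boldsymbol f)$ has depth zero and $\mathsf s (\boldsymbol f) \ge \mathsf A (d)$.
\end{lemma}

\begin{proof}
By Theorem \ref{4.1}, there are forms $f_1, \ldots, f_6 \in k[X]$ of degree $d$ whose ideal exposes a set $Y$ with $|Y| = \mathsf A (d)$. Let $a_x$, $K$ and $w$ be as in Definition \ref{3.1}. We adjoin a new variable $t_y$ for each $y \in Y$, denote the resulting ring by $S$, fix some $z \in Y$, and set
\[
f_7 = \sum_{y \in Y} y \, t_y^{d-1} \quad \text{and} \quad f_8 = t_z^d \,.
\]
By Lemma \ref{3.2}, the ideal $(f_1, \ldots, f_7)$ contains $xw$ for all $x \in X$ and $t_y^{d-1} w$ for all $y \in Y$. On the other hand, $(\boldsymbol f) \subset KS + (t_y \mid y \in Y)$, and so $w \notin (\boldsymbol f)$. Thus $S/(\boldsymbol f)$ has depth zero.

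Let $B = k[X]/K$ and let $\varepsilon \colon S \to B$ be the homomorphism which reduces modulo $K$ and maps every $t_y$ to zero. Since $wf_8 \in (f_1, \ldots, f_7)$, there is a syzygy of $\boldsymbol f$ with last entry $w$, and $\varepsilon (w) \ne 0$. Hence every generating set of $\Syz (\boldsymbol f)$ contains a vector $(c_1, \ldots, c_8)$ with $\varepsilon (c_8) \ne 0$. We show that $\deg c_8 \ge |Y|$.

In the polynomial ring $B[t_y \mid y \in Y]$ we have $c_7 f_7 + c_8 f_8 = 0$. Let $\gamma \in B$ be the coefficient of $t_z$ in $c_7$. Comparing the coefficients of $t_z^d$, and those of $t_z t_y^{d-1}$ for $y \ne z$ (here we use that $d \ge 3$), we obtain
\[
\varepsilon (c_8) = - z \gamma \qquad \text{and} \qquad y \gamma = 0 \quad \text{for all} \ y \in Y \setminus \{z\} \,.
\]
We express $\gamma$ in the basis of $B$ which consists of the monomials outside $K$. By the second set of equations, every monomial of $\gamma$ is divisible by $y^{a_y-1}$ for all $y \in Y \setminus \{z\}$. By the first equation, every monomial of the nonzero element $\varepsilon (c_8)$ is then divisible by all variables in $Y$. Thus $\deg c_8 \ge |Y|$.
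\end{proof}

\begin{lemma} \label{5.5}
Let $\boldsymbol f = (f_1, \ldots, f_r)$ be a tuple of nonzero forms of degree $d \ge 1$ in $S$, let $a \ge r$, and let $S' = S[p,q]$ with new variables $p$ and $q$. We set
\[
g = \sum_{j=1}^r p^{j-1} q^{r-j} f_j \quad \text{and} \quad \boldsymbol f' = (p^a, q^a, g) \,.
\]
Then $\deg g = d+r-1$ and $\mathsf s (\boldsymbol f') \ge \mathsf s (\boldsymbol f)$. If $S/(\boldsymbol f)$ has depth zero, then so does $S'/(\boldsymbol f')$.
\end{lemma}

\begin{proof}
We set $\omega = (pq)^{a-1}$ and $b_i = p^{a-i} q^{a-1-r+i}$ for $i \in [1,r]$. Then
\[
b_i \, p^{j-1} q^{r-j} = p^{a-1+j-i} q^{a-1+i-j}
\]
equals $\omega$ if $i=j$, and it lies in $(p^a, q^a)$ otherwise. Hence
\begin{equation} \label{recover}
b_i g \equiv \omega f_i \mod (p^a, q^a) \quad \text{for all} \ i \in [1,r] \,.
\end{equation}

Suppose that $S/(\boldsymbol f)$ has depth zero, and choose a form $w \in S \setminus (\boldsymbol f)$ with $\mathfrak m w \subset (\boldsymbol f)$. By \eqref{recover}, we have $\mathfrak m \, \omega w \subset (\boldsymbol f')$, and clearly $p \omega, q \omega \in (\boldsymbol f')$. But $\omega w$ does not lie in $(p^a, q^a, f_1, \ldots, f_r)$, and this ideal contains $(\boldsymbol f')$. Thus $S'/(\boldsymbol f')$ has depth zero.

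We regard elements of $S'$ as polynomials in $p$ and $q$ with coefficients in $S$. For $\sigma = (c', c'', c) \in \Syz (\boldsymbol f')$, let $\lambda (\sigma) = (c_1, \ldots, c_r)$, where $c_i$ is the coefficient of $b_i$ in $c$. The coefficient of $\omega$ in $cg$ equals $\sum_i c_i f_i$, and it vanishes because $cg \in (p^a, q^a)$. Conversely, if $(c_1, \ldots, c_r) \in \Syz (\boldsymbol f)$, then $c = \sum_i c_i b_i$ satisfies $cg \in (p^a, q^a)$ by \eqref{recover}. Thus $\lambda \colon \Syz (\boldsymbol f') \to \Syz (\boldsymbol f)$ is a surjective $S$-linear map.

Let $\Sigma$ be a generating set of the $S'$-module $\Syz (\boldsymbol f')$ whose entries have degree at most $\mathsf s (\boldsymbol f')$. Then the vectors $\lambda (p^i q^j \sigma)$, where $i, j \ge 0$ and $\sigma \in \Sigma$, generate $\Syz (\boldsymbol f)$ over $S$. Each of their nonzero entries is a coefficient of an entry of some $\sigma \in \Sigma$, and so it has degree at most $\mathsf s (\boldsymbol f')$.
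\end{proof}

\begin{proof}[Proof of Proposition \ref{5.2}]
We apply Lemma \ref{5.5}, with $r=8$ and $a = d+7$, to the tuple from Lemma \ref{5.4}, and we obtain three forms of degree $d+7$. A second application, with $r = a = 3$ and two further variables $p$ and $q$, gives a triple $\boldsymbol f = (p^3, q^3, g)$ with $\deg g = d+9$ in a polynomial ring $S$. The form $g$ is nonzero and of degree two in $p$ and $q$. Hence $g \notin (p^3, q^3)$, and $\boldsymbol f$ minimally generates an ideal $I$. By Lemmas \ref{5.4} and \ref{5.5}, we have $\mathsf s (\boldsymbol f) \ge \mathsf A (d)$, and $S/I$ has depth zero. Therefore $\pd (S/I) = \dim S \ge \mathsf A (d)$.
\end{proof}

\end{document}
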